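\documentclass[10pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\hh}{\mathfrak h}
\newcommand{\g}{\mathfrak g}
\newcommand{\z}{\mathfrak z}
\newcommand{\pp}{\mathsf p}
\newcommand{\tp}{\tilde{\mathsf p}}
\newcommand{\qq}{\mathsf q}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\supp}{supp}

\title[Dispersion on the Engel group and other Carnot groups]{On dispersion for the Schr\"odinger and wave equations on the Engel group and other Carnot groups}
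\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the large time decay of spectrally localized solutions to the Schr\"odinger and wave equations associated with a sublaplacian. On the Engel group, we prove that both equations disperse at the rate $|t|^{-1}$ and that this rate is optimal. We also determine all the Strichartz exponents of the Schr\"odinger equation. On an arbitrary Carnot group, we prove that waves travelling along the center are the only obstruction to dispersion, and that the wave equation disperses at a polynomial rate unless the group is $\R$. The sharp results rely on estimates for the Montgomery family of quartic oscillators which are uniform in both the parameter and the label of the eigenvalue.
\end{abstract}

\maketitle

{\small
\noindent{\sl Keywords:} Dispersive estimates, Strichartz estimates, Engel group, Carnot groups, quartic oscillator.

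\noindent{\sl AMS Subject Classification (2020):} 35R03, 43A80, 35Q41, 35L05, 34L40.}

\tableofcontents

\section{Introduction and main results}

We consider the large time behavior of the family (indexed by $a>0$) of propagators
$$U_a(t):=e^{itL^{a/2}}\varphi(L),\qquad 0\neq\varphi\in C_c^\infty((0,\infty);\R),$$
on a Carnot group $G$ of step $k$. Here $\g=\g_1\oplus\dots\oplus\g_k$ is the Lie algebra of $G$, and $L=-\sum X_i^2$ is the sublaplacian associated with an orthonormal basis of $\g_1$, acting by left invariant vector fields. The values $a=2$ and $a=1$ correspond to the Schr\"odinger and wave equations. Dispersion, that is, the decay of $\|U_a(t)\|_{L^1\to L^\infty}$, has been investigated in several settings:
\begin{itemize}
\item on the Heisenberg group, where Bahouri, G\'erard and Xu \cite{BGX} proved that waves decay like $|t|^{-1/2}$, whereas the Schr\"odinger equation does not disperse at all;
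\item on groups of Heisenberg type \cite{DH,ST} and, under a nondegeneracy assumption, on other groups of step two \cite{BFG}, where one relies on the explicit spectrum of the harmonic oscillator;
\item on the Engel group, the simplest group of step three, where Benedetto \cite{Ben} found obstructions to certain Strichartz and local smoothing estimates. See also \cite{BBGL} for the Fourier analysis on this group, \cite{HY} for a sharp multiplier theorem, and \cite{CL} for waves in the related Martinet structure.
\end{itemize}
To our knowledge, no decay estimate was known on the Engel group, nor any general result beyond step two.

The Engel group is $\R^4$ with
$$L=-X_1^2-X_2^2,\qquad X_1=\partial_1,\quad X_2=\partial_2+x_1\partial_3+\tfrac12x_1^2\partial_4 .$$
Its homogeneous dimension is $7$. The Fourier transform reduces $L$ to the Montgomery family
$$\hh(\alpha):=-\frac{d^2}{ds^2}+\Big(\frac{s^2}2-\alpha\Big)^2,\qquad\alpha\in\R,$$
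whose eigenvalues $\lambda_1(\alpha)<\lambda_2(\alpha)<\cdots$ are not explicit. Helffer and L\'eautaud \cite{HL} expected dispersion to be governed by the critical points of the $\lambda_j$. With this motivation, they proved that $\lambda_j$ has a single, nondegenerate, critical point for $j=1$ and for $j$ large.

Our first main result answers the question that motivated their work.

\begin{theorem}\label{t:disp}
Let $G$ be the Engel group. Set $\sigma_a=1$ for $a\ne3$ and $\sigma_3=\frac12$. For every $a>0$ there is $C>0$ such that
$$\|U_a(t)\|_{L^1\to L^\infty}\le C(1+|t|)^{-\sigma_a}\quad\text{for all }t\in\R,$$
and $\|U_a(t)\|_{L^1\to L^\infty}\ge C^{-1}|t|^{-\sigma_a}$ for $|t|$ large. In particular, the optimal decay rate is $|t|^{-1}$ for both the Schr\"odinger and the wave equations.
\end{theorem}

Our second main result concerns Strichartz estimates. Call $(q,p)\in[2,\infty]^2$ \emph{admissible} if $\frac1q+\frac1p\le\frac12$ and $(q,p)\ne(2,\infty)$.

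\begin{theorem}\label{t:str}
Let $G$ be the Engel group and $(q,p)\in[2,\infty]^2$.
\begin{enumerate}
\item The estimate $\|U_2(t)f\|_{L^q(\R;L^p(G))}\le C\|f\|_{L^2}$ holds if and only if $(q,p)$ is admissible.
\item If $a\ne3$, $(q,p)$ is admissible and $q<\infty$, then
$$\|e^{itL^{a/2}}f\|_{L^q(\R;L^p(G))}\le C\|L^{\gamma/2}f\|_{L^2},\qquad\gamma=\frac72-\frac7p-\frac aq.$$
\end{enumerate}
\end{theorem}

These estimates are scale invariant, and thus apply to critical nonlinear problems. Here is an example, in which $\dot H^3$ has the norm $\|L^{3/2}\cdot\|_{L^2}$.

\begin{cor}\label{c:nls}
On the Engel group, for initial data small in $\dot H^3$, the equation $i\partial_tu+Lu=\pm|u|^4u$ has a global solution in $C(\R;\dot H^3)\cap L^4(\R;L^\infty)$, and $e^{-itL}u(t)$ converges in $\dot H^3$ as $t\to\pm\infty$.
\end{cor}

Finally, we turn to an arbitrary Carnot group. Let $\z$ be the center of $\g$, let $\g_a=\{0\}$ if $a\notin\{1,\dots,k\}$, and set $\tau_xf(y)=f(x^{-1}y)$. A \emph{travelling wave} is a nonzero $f\in L^2(G)$ such that, for some $Z\in\z\cap\g_a$,
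$$e^{itL^{a/2}}f=\tau_{\exp(tZ)}f\quad\text{for all }t\in\R.$$
The counterexample of \cite{BGX} is of this form. Our last main result says that there is no other obstruction.

\begin{theorem}\label{t:gen}
Let $G$ be a Carnot group of step $k$ and of dimension at least $2$, and let $a>0$.
\begin{enumerate}
\item $\|U_a(t)\|_{L^1\to L^\infty}\to0$ as $|t|\to\infty$ if and only if there is no travelling wave.
\item If $a=1$, or if $\z\cap\g_a=\{0\}$, then $\|U_a(t)\|_{L^1\to L^\infty}\le C(1+|t|)^{-\sigma}$ with $\sigma=\frac1{5k+20}$.
\end{enumerate}
\end{theorem}

Hence the wave equation disperses, and by \cite{KT} satisfies global Strichartz estimates, on every Carnot group other than $\R$. So does the Schr\"odinger equation whenever $k\geq3$ and $\z=\g_k$, which includes all free and all filiform Carnot groups of step at least three. The exponent $\sigma$ is not meant to be optimal. We do not know whether travelling waves with $a=2$ exist on some group of step at least three, nor whether the range of exponents in Theorem~\ref{t:str}(2) is optimal for $a=1$.

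\medskip
The kernel of $U_a(t)$ on the Engel group is a sum over $j$ of three-dimensional oscillatory integrals. As in \cite{BBGL,HL}, several regimes of $(j,\alpha)$ have to be distinguished.

In the first regime, $\alpha\lesssim j^{2/3}$, the phase is always nondegenerate in two directions, but these directions change near a critical point of $\lambda_j$. The main difficulty is the summation over $j$, because derivatives of eigenvalues and eigenfunctions grow with $j$, especially near the top of the potential barrier. We reduce each integral to the measure of a sublevel set of the gradient of the phase, which keeps the losses summable.

The second regime, $\alpha\gg j^{2/3}$, is that of the double well. There the group resembles its Heisenberg quotient, on which the Schr\"odinger equation does not disperse. Infinitely many dyadic scales of $\alpha$ are involved, and we show that only boundedly many of them are stationary at a given point $(t,x)$. This regime also provides the counterexamples in Theorem~\ref{t:str}(1).

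Sections~\ref{s:prel} and \ref{s:unif} contain the spectral estimates. Theorems~\ref{t:disp} and \ref{t:str} are proved in Sections~\ref{s:osc} and \ref{s:str}. The proof of Theorem~\ref{t:gen}, in Section~\ref{s:gen}, is independent of the rest and uses no eigenfunction expansion.

\section{Preliminaries}\label{s:prel}

Implicit constants in $\lesssim$ and $\approx$ may depend on $a$, $\varphi$ and orders of differentiation, but never on $j,\alpha,t,x$. We write $\|\cdot\|$ for the $L^2$ norm.

\subsection{Classical results}
The eigenvalues $\lambda_j(\alpha)$ are simple and analytic in $\alpha$. We choose real normalized eigenfunctions $u_j(\cdot,\alpha)$, smooth in $\alpha$ with values in $\mathcal S(\R)$. The function $u_j$ has $j-1$ zeros and the parity of $j+1$. We often drop the index $j$, write $\lambda'=\partial_\alpha\lambda$ and $u'=\partial_su$, and set
$$\pp=\tfrac12s^2-\alpha,\qquad V=\pp^2,\qquad Q=u'^2+(\lambda-V)u^2,\quad\text{so that }Q'=-2s\pp u^2.$$
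The Feynman--Hellmann and virial identities read (see \cite[Section 2]{HL})
\begin{equation}\label{e:vir}
\lambda'=-2\int_\R\pp u^2ds,\qquad3\|\pp u\|^2=\lambda+\alpha\lambda',\qquad3\|u'\|^2=2\lambda-\alpha\lambda'.
\end{equation}
If $\mathcal A$ is a product of $N$ factors equal to $\partial_s$ or $\pp$, then, uniformly in $\alpha$,
\begin{equation}\label{e:max}
\|\mathcal Av\|\lesssim\|\hh(\alpha)^{N/2}v\|,\qquad v\in\mathcal S(\R).
\end{equation}
This is the image, under the Fourier transform described next, of the maximal estimate $\|X_{i_1}\cdots X_{i_N}f\|\lesssim\|L^{N/2}f\|$ on the Engel group \cite{Fol,HN}.

\subsection{The kernel on the Engel group}
Write $x=(x_1,x')$. The Fourier transform in $x'$ turns $L$ into
$$H_\xi=-\partial_1^2+\big(\xi_2+\xi_3x_1+\tfrac12\xi_4x_1^2\big)^2=H_{-\xi}.$$
On $\{\xi_4>0\}$ we use the coordinates
\begin{equation}\label{e:coord}
\xi_2=\tfrac12\rho^3\theta^2-\rho\alpha,\quad\xi_3=\rho^3\theta,\quad\xi_4=\rho^3,\qquad d\xi=3\rho^6d\rho\,d\alpha\,d\theta.
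\end{equation}
Then $H_\xi=\rho^2\hh(\alpha)$ in the variable $s=\rho(x_1+\theta)$. The convolution kernel of $U_a(t)$ is therefore $3(2\pi)^{-3}\big(K(x_1,x')+K(x_1,-x')\big)$, where (compare \cite{BBGL,HY})
\begin{equation}\label{e:K}
K(x)=\sum_{j\ge1}\int e^{i(t\rho^a\lambda_j(\alpha)^{a/2}+\xi\cdot x')}\varphi(\rho^2\lambda_j(\alpha))\,u_j(\rho\theta+\rho x_1,\alpha)u_j(\rho\theta,\alpha)\,\rho^7d\rho\,d\alpha\,d\theta.
\end{equation}
This converges absolutely, since $\sum_j\int\lambda_j^{-7/2}d\alpha<\infty$ by the next lemma. The upper bound in Theorem~\ref{t:disp} is thus a bound on $\sup|K|$ for $t\ge1$. Negative times follow by complex conjugation.

\subsection{Size of the eigenvalues}
Let $\alpha_\pm=\max(\pm\alpha,0)$. On $\R_+$, the potential $V$ reaches its minimum $\alpha_-^2$ at $s_0=\sqrt{2\alpha_+}$, and
$$V(s)-\alpha_-^2\approx|\alpha|(s-s_0)^2+(s-s_0)^4,\qquad s\ge0.$$
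Hence, for $\kappa>0$, the interval $I_\kappa=\{s\ge0:V\le\alpha_-^2+\kappa\}$ has length
\begin{equation}\label{e:w}
w(\kappa)\approx\min\big(\kappa^{1/4},(\kappa/|\alpha|)^{1/2}\big),
\end{equation}
and $I_\kappa\cap[s_0,\infty)$ has comparable length. We introduce
\begin{equation}\label{e:par}
\mu=|\alpha|+j^{2/3},\qquad n=\lambda_j(\alpha)/\sqrt\mu,\qquad J=n\log(3j).
\end{equation}

\begin{lemma}\label{l:size}
For $\kappa=\lambda_j(\alpha)-\alpha_-^2$, we have $w(\kappa)\sqrt\kappa\approx j$ and $\kappa\approx j\sqrt\mu$. In particular, $\lambda\approx\mu^2$ if $\alpha_+\lesssim j^{2/3}$, $\lambda\approx j\sqrt\mu$ if $\alpha\ge0$, and $n\gtrsim j$ in all cases.
\end{lemma}

\begin{proof}
Sturm comparison on $I_{\kappa/2}$ gives $j\gtrsim w\sqrt\kappa$. The function $u$ has at most one zero in each component of $\{V>\lambda\}$ and at most $1+w\sqrt\kappa/\pi$ zeros in $I_\kappa$, so $j\lesssim1+w\sqrt\kappa$. Next, $\|u'\|^2+\int(V-\alpha_-^2)u^2=\kappa$. Thus at least half of the mass of $u^2$ lies in $\pm I_{2\kappa}$, while $\|u\|_\infty^2\le\|u\|\|u'\|\le\sqrt\kappa$. This gives $w\sqrt\kappa\gtrsim1$. Hence $w\sqrt\kappa\approx j$, and the rest follows from \eqref{e:w}.
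\end{proof}

\section{Uniform estimates for the Montgomery family}\label{s:unif}

\subsection{Gaps and kinetic energy}
The following lemma is a uniform form of the Liouville--Green approximation. The logarithm is the usual effect of the top of the barrier; see \cite{CP} and the related cluster estimate in \cite[Section 3]{HY}.

\begin{lemma}\label{l:ode}
Let $E\in[\lambda_j,\lambda_{j+2}]$ and $\kappa=E-\alpha_-^2$. Let $v$ be a real solution of $v''+(E-V)v=0$ on $I$, where either $I=[0,s_0]$ and $v(0)v'(0)=0$, or $I=[s_0,\infty)$ and $v\in L^2(I)$. Then
$$\int_Iv^2\lesssim\frac{\log(3j)}{\sqrt\mu}\,e(v),\qquad e(v):=\kappa^{1/2}v(s_0)^2+\kappa^{-1/2}v'(s_0)^2.$$
\end{lemma}

\begin{proof}
Set $k=E-V$, $m=k^{-1/2}$, $w=w(\kappa)$ and $\delta^2=w/\sqrt\kappa$. By Lemma~\ref{l:size}, $\delta^2\approx j/\kappa\approx\mu^{-1/2}$ and $w^2/\delta^2\approx j$. Note that $m'(s_0)=0$. Let $I'\subset I$ be the largest interval containing $s_0$ on which $k>0$ and $|m'|\le1$, and let $s_1$ be its other endpoint.

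On $I'$, the function $\mathcal E=mv'^2+v^2/m-m'vv'$ is comparable to $mv'^2+v^2/m$, and $|\mathcal E'|=|m''vv'|\le|m''|\mathcal E$. Since $4m''=(3k'^2-2kk'')k^{-5/2}$ has at most six zeros, we have $\int_{I'}|m''|\le14$. Therefore
\begin{equation}\label{e:wkb}
mv'^2+v^2/m\approx e(v)\quad\text{on }I'.
\end{equation}

Let $d(s)$ be the distance from $s\in I_\kappa=[s_-,s_+]$ to $\{s_-,s_+\}$. We claim that $k\gtrsim\kappa d^2/w^2$, that is, $m\lesssim\delta^2/d$. For $\alpha<0$ this follows from the concavity of $k$. For $\alpha\ge0$ we have $s_+^2\approx\kappa/w^2$ and $ws\ge w(s_-+d)\ge ds_+$, so that
$$4k\ge(s_+^2-s^2)(s^2-s_-^2)\ge\tfrac12dw\,s_+s\ge\tfrac12s_+^2d^2 .$$
We also have $m\lesssim\delta$ on $I'$. Indeed, $m$ is $1$-Lipschitz there and $m(s_0)\lesssim\delta$. Moreover, a point of $I'$ farther than $2\delta$ from $s_0$ is within $\delta$ of a point of $I'$ where $d\ge\delta$. Consequently,
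$$\int_{I'}v^2\lesssim e(v)\int_{I_\kappa}\min(\delta,\delta^2/d)\,ds\lesssim\delta^2\log(3j)\,e(v).$$

If $I'\ne I$, then $|m'(s_1)|=1$. Parametrize $I\setminus I'$ by $z=|s-s_1|/m(s_1)$, which ranges from $0$ to some $z_*\le\infty$. The equation becomes $v_{zz}+\tilde kv=0$, where $\tilde k$ is a quartic polynomial, decreasing on $(0,z_*)$, with $\tilde k(0)=1$ and $\tilde k'(0)=-2$. Markov's inequality on $[0,z]$ gives $2\le16(1-\tilde k(z))/z$. Hence $\tilde k\geq-1$ exactly on an interval $[0,z_1]$ with $z_1\le16$. On this interval, Gronwall's lemma and \eqref{e:wkb} yield $v^2+v_z^2\lesssim m(s_1)e(v)$. Beyond it,
$$\int_{z_1}^{z_*}v^2dz\le\int_{z_1}^{z_*}(v_z^2-\tilde kv^2)\,dz=-(vv_z)(z_1)\lesssim m(s_1)e(v).$$
Thus $\int_{I\setminus I'}v^2ds\lesssim m(s_1)^2e(v)\lesssim\delta^2e(v)$.
\end{proof}

\begin{prop}\label{p:gap}
We have $\lambda_{j+2}-\lambda_j\gtrsim\lambda_j/J$ and $\|u_j'\|^2\gtrsim j\lambda_j/J$.
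\end{prop}

\begin{proof}
Note that $\lambda_j/J=\sqrt\mu/\log(3j)$, and let $\kappa=\lambda_j-\alpha_-^2$. For $E\in[\lambda_j,\lambda_{j+2}]$, let $v_-$ be the solution with the parity of $u_j$, and $v_+$ the solution decaying at $+\infty$. The Pr\"ufer angles $\vartheta_\pm(E)=\arg(v_\pm'+i\sqrt\kappa v_\pm)(s_0)$ satisfy
$$\partial_E\vartheta_-=\frac{\sqrt\kappa\int_0^{s_0}v_-^2}{(v_-'^2+\kappa v_-^2)(s_0)},\qquad\partial_E\vartheta_+=-\frac{\sqrt\kappa\int_{s_0}^\infty v_+^2}{(v_+'^2+\kappa v_+^2)(s_0)}.$$
Since $E-\alpha_-^2\approx\kappa$, Lemma~\ref{l:ode} gives $0<\partial_E(\vartheta_--\vartheta_+)\lesssim J/\lambda_j$. The first assertion follows, because $\vartheta_--\vartheta_+\in\pi\mathbb Z$ at both $\lambda_j$ and $\lambda_{j+2}$.

Lemma~\ref{l:ode} also gives $e(u)\gtrsim\lambda/J$. On $I_*=I_{\kappa/2}\cap[s_0,\infty)$, we have $k:=\lambda-V\ge\kappa/2$ and $(Q/k)'=-k'u'^2/k^2\ge0$. Hence $Q\ge\frac12Q(s_0)=\frac12\sqrt\kappa\,e(u)$ on $I_*$. Let $\chi$ be a cutoff supported in $I_*$, equal to $1$ on half of it, with $|\chi'|\lesssim1/w\lesssim\sqrt\kappa$. From $\int\chi^2ku^2=\int(\chi^2u'^2+2\chi\chi'uu')$ and Cauchy--Schwarz, we get $\int\chi^2ku^2\lesssim\|u'\|^2$. Thus $\|u'\|^2\gtrsim\int\chi^2Q\gtrsim w\sqrt\kappa\,e(u)\gtrsim j\lambda/J$.
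\end{proof}

\subsection{Derivatives with respect to the parameter}

\begin{prop}\label{p:der}
For all integers $k\ge1$ and $i,l,N\ge0$,
$$|\partial_\alpha^k\lambda|\lesssim\lambda J^{k-1}\mu^{-k},\qquad|\partial_\alpha^i\partial_s^lu|\lesssim J^i\lambda^{\frac14+\frac{l-i}2}\big(1+|\pp|/\sqrt\lambda\big)^{-N}.$$
\end{prop}

\begin{proof}
Fix $(j,\alpha)$ and set $\|v\|_N=\|(1+\hh(\alpha)/\lambda)^{N/2}v\|$. By \eqref{e:max}, this norm is equivalent to the sum of the $\|\mathcal Av\|$ over all products $\mathcal A$ of at most $N$ factors $\lambda^{-1/2}\partial_s$ or $\lambda^{-1/2}\pp$. Let $H(\tau)$ be one of the two families
$$\hh\big(\alpha+\tau\sqrt\lambda/J\big),\qquad-(1+\tau/J)^{-1}\partial_s^2+(1+\tau/J)^2\pp^2.$$
By dilation, the second is unitarily equivalent to $\hh(\alpha+\tau\alpha/J)$. Both preserve parity, and their $\tau$-derivatives at $0$ satisfy $\|H^{(k)}v\|_N\lesssim(\lambda/J)\|v\|_{N+2}$ for $k\ge1$. The $\tau$-derivatives of the $j$-th eigenpair satisfy
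$$(\hh(\alpha)-\lambda)u^{(k)}=\sum_{i=1}^k\binom ki\big(\lambda^{(i)}-H^{(i)}\big)u^{(k-i)}.$$
We show by induction that $|\lambda^{(k)}|\lesssim\lambda/J$ and $\|u^{(k)}\|_N\lesssim1$ for all $N$. The scalar product with $u$ gives the first bound. The normalization gives $|(u^{(k)},u)|\lesssim1$. Finally, on functions orthogonal to $u$ and of the same parity, Proposition~\ref{p:gap} (for $j$ and $j-2$) gives $\|(\hh(\alpha)-\lambda)^{-1}v\|_{N+2}\lesssim(J/\lambda)\|v\|_N$. This closes the induction.

The eigenvalue estimate follows, since $\max(\sqrt\lambda,|\alpha|)\gtrsim\mu$. The eigenfunction estimate follows from the first family and the inequality $\|v\|_\infty^2\le\|v\|\|v'\|$, applied to $v=\pp^N\partial_s^l\partial_\alpha^iu$.
\end{proof}

\subsection{The first derivative in the regime $\alpha\gg j^{2/3}$}

\begin{lemma}\label{l:dw}
There is $C_0$ such that $\frac14\le\alpha\lambda_j'/\lambda_j\le\frac34$ whenever $\alpha\ge C_0j^{2/3}$.
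\end{lemma}

\begin{proof}
We use the commutator identity $\int mV'u^2=2\int m'u'^2-\frac12\int m'''u^2$ with $m(s)=s_0^{-1}\chi(s/s_0)$, where $\chi$ is smooth and $\chi(z)=1/z$ for $|z|\ge\frac12$. Since $(s/s_0)^2-1=\pp/\alpha$, we have
$$mV'=2\pp+O(\pp^4/\alpha^3),\qquad2\alpha m'=-1+O(|\pp|/\alpha),\qquad m'''=O(\alpha^{-2}).$$
In the present regime, $\sqrt\lambda/\alpha\approx(j^{2/3}/\alpha)^{3/4}$ is small and $\lambda\gtrsim1$. So \eqref{e:vir} and \eqref{e:max} give $\alpha\lambda'=\|u'\|^2+O(\lambda^{3/2}/\alpha)$. With the last identity in \eqref{e:vir}, this yields $\alpha\lambda'/\lambda=\frac12+O(\sqrt\lambda/\alpha)$.
\end{proof}

\subsection{The second derivative at almost critical points}

\begin{prop}\label{p:nd}
There is $c_0>0$ such that, for all $j$ and $\alpha$,
$$\mu|\lambda_j'(\alpha)|\le c_0\lambda_j(\alpha)\quad\Longrightarrow\quad\lambda_j''(\alpha)\ge c_0.$$
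\end{prop}

At exact critical points, this is the nondegeneracy proved in \cite{HL} for $j=1$ and for large $j$, and conjectured there for all $j$. Our application requires the uniform statement. The value $Q(0)$ was used in \cite{DaHe,PK,HL} to locate critical points; here we use $Q$ on the whole half-line.

\begin{proof}
Assume that $\eta:=\mu|\lambda'|/\lambda$ is small. By Lemma~\ref{l:dw}, $\alpha<C_0j^{2/3}$, so that $\lambda\approx\mu^2$ and $|\lambda'|\lesssim\eta\mu$. In this proof we work on $\R_+$, normalize $\int_0^\infty u^2=1$, and write $\av f=\int_0^\infty fu^2ds$. Set
$$\bar s=\av s,\qquad b=\av{s^2}^{1/2},\qquad D=\av{(s-\bar s)^2},\qquad\tp=\pp+\tfrac12\lambda'=\tfrac12(s^2-b^2).$$

\emph{Step 1: the variance.} By \eqref{e:vir}, $\av{\tp^2}=\frac13(\lambda+\alpha\lambda')-\frac14\lambda'^2\gtrsim\mu^2$. By \eqref{e:max}, $\av{s^6}\lesssim\mu^3$. Since
$$4\av{\tp^2}\le\av{(s^2-\bar s^2)^2}\le D^{1/2}\av{(s+\bar s)^6}^{1/2}$$
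and $D\le b^2$, we obtain $D\approx b^2\approx\mu$.

\emph{Step 2: auxiliary functions.} Define
$$M(s)=2\int_s^\infty\tp u^2dy,\qquad R(s)=\int_s^\infty M\,dy,\qquad Q_0=sM+R=2\int_s^\infty y\tp u^2dy.$$
Then $M(0)=0$, and $M>0$ on $(0,\infty)$ because $\tp$ changes sign once. Moreover, $Q=Q_0-\lambda'\int_s^\infty yu^2dy$. The ratio $Q_0/\int_s^\infty yu^2dy$ is a weighted mean of the increasing function $2\tp$ over $[s,\infty)$, so it increases with $s$. At $s=0$ it equals $\av{(s-\bar s)^2(s+\bar s)}/\bar s\ge D$. Hence $Q=(1+O(\eta))Q_0>0$, uniformly on $[0,\infty)$.

Let $m=M/Q$ and $m_0=M/Q_0$. We have $sm_0<1$, and $m_0'=M'(1-sm_0)/Q_0\ge0$ on $[0,b]$. Therefore
\begin{equation}\label{e:m}
0\le m_0\le\frac1{\max(s,b)},\qquad m=(1+O(\eta))m_0 .
\end{equation}

\emph{Step 3: a formula for $\lambda''$.} Let $v=\partial_\alpha u$ and $k=\lambda-V$. Then $v''+kv=-2\tp u$, whence $uv'-u'v=M$. Differentiating the first identity in \eqref{e:vir} gives $\frac12\lambda''=1-2\int_0^\infty\tp uv$. With $\sigma=(u'v'+kuv)/Q$, one checks that
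$$v=\sigma u-mu',\qquad v'=\sigma u'+kmu.$$
Differentiating the first relation and comparing with the second, we find $\sigma'u=m'u'$. Hence
$$m'=-2u^2(\tp-s\pp m)/Q,\qquad\sigma'=-(u^2)'(\tp-s\pp m)/Q.$$
We integrate by parts twice. There are no boundary terms, since $m$ is bounded, $m(0)=0$ and $M\sigma=m(u'v'+kuv)$. We obtain
$$2\int\tp uv=-\int M'\sigma-\int\tp m(u^2)'=-\int(2\tp m-s\pp m^2)(u^2)'=\av{(2\tp m-s\pp m^2)'}.$$
Expanding the derivative gives
$$\tfrac12\lambda''=\big\langle(1-sm)^2+\pp m^2+4u^2(\tp-s\pp m)^2/Q\big\rangle.$$
By \eqref{e:m}, $|\tp|m_0^2\le\frac12$ and $|\lambda'|m_0^2\lesssim\eta$. Therefore
\begin{equation}\label{e:l2}
\tfrac12\lambda''\ge\av{(1-sm_0)^2}+\av{\tp m_0^2}-C\eta .
\end{equation}

\emph{Step 4: conclusion.} The function $B(s)=\int_0^{M(s)}y^2(sy+R(s))^{-2}dy$ vanishes at $0$ and at $\infty$, and
$$B'=M'm_0^2+2\int_0^M\frac{y^2(M-y)}{(sy+R)^3}\,dy\ge-2\tp u^2m_0^2.$$
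Integrating, we get $\av{\tp m_0^2}\ge0$. Next, \eqref{e:m} gives $1-sm_0\ge(b^2-s^2)_+/(2b^2)$, and
$$\av{(b^2-s^2)_+}=\tfrac12\av{|s^2-b^2|}\ge\tfrac12\av{(s-b)^2}\ge\tfrac12D.$$
Thus \eqref{e:l2} yields $\frac12\lambda''\ge\big(D/(4b^2)\big)^2-C\eta$, and Step~1 concludes the proof.
\end{proof}

\section{Oscillatory integrals and proof of Theorem~\ref{t:disp}}\label{s:osc}

\subsection{Dyadic decomposition and rescaling}
For $j\ge1$ and $l\in\mathbb Z$, set $\mu_*=2^{|l|}j^{2/3}$. We insert in \eqref{e:K} a dyadic partition of unity $1=\sum_l\chi_l(\alpha/\mu_*)$. Here $\chi_l$ has uniformly bounded derivatives and is supported in $\mathcal I_l$, with $\mathcal I_0=[-2,2]$ and $\mathcal I_l=\pm[\frac12,2]$ for $\pm l>0$. This gives $K=\sum K_{j,l}$.

By Lemma~\ref{l:size}, on each piece the quantities in \eqref{e:par} are comparable to constants. From now on, $n$ and $J=n\log(3j)$ denote these constants. Precisely, we set
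$$(n,\Lambda)=\begin{cases}(2^{3|l|/2}j,\ 1)&\text{if }l\le0,\\(j,\ 2^{3l/4})&\text{if }l\ge0,\end{cases}\qquad\lambda_*=n\sqrt{\mu_*}=\frac{\mu_*^2}{\Lambda^2},$$
so that $\lambda_j(\alpha)\approx\lambda_*$. The change of variables $\rho=r/\sqrt{\lambda_*}$, $\alpha=\mu_*A$, $\theta=\sqrt{\lambda_*\mu_*}\,\Theta$ gives
$$K_{j,l}=n^{-3}\int e^{itP}\,b\;dr\,dA\,d\Theta,\qquad P=r^af(A)-XrA+r^3\qq(\Theta).$$
Here
$$f(A)=\Big(\frac{\lambda_j(\mu_*A)}{\lambda_*}\Big)^{a/2},\qquad X=\frac{\Lambda x_2}t,\qquad\qq(\Theta)=\tfrac12X\Theta^2+Y\Theta+Z,$$
with real constants $Y,Z$ whose values will not matter, and
$$b=r^7\chi_l(A)\varphi(r^2f^{2/a})\,\lambda_*^{-1/2}\,u_j\big(r(\sqrt{\mu_*}\Theta+x_1/\sqrt{\lambda_*}),\mu_*A\big)\,u_j\big(r\sqrt{\mu_*}\Theta,\mu_*A\big).$$
The amplitude is supported in $\Omega=[r_1,r_2]\times\mathcal I_l\times\R$, with fixed $r_2>r_1>0$.

Proposition~\ref{p:der} gives $f\approx1$ and $|f^{(k)}|\lesssim J^{k-1}$ for $k\ge1$. On the eigenfunctions, $r\partial_r$, $\partial_\Theta$ and $\partial_A$ act as $s\partial_s$, $r\sqrt{\mu_*}\partial_s$ and $\mu_*\partial_\alpha$. We have $s^2\lesssim\mu_*(1+|\pp|/\sqrt{\lambda_*})$ and $\sqrt{\mu_*\lambda_*}=\Lambda n$. The same proposition therefore yields
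\begin{equation}\label{e:amp}
|\partial^\beta b|\lesssim(\Lambda J)^{|\beta|}W,\qquad W:=\mathbf 1_\Omega\,\big(1+\Lambda|\tfrac12r^2\Theta^2-A|\big)^{-2}.
\end{equation}
Since $A\approx1$ whenever $\Lambda>1$, the weight satisfies
\begin{equation}\label{e:W}
W\lesssim(1+|\Theta|)^{-4},\qquad\int_\R W\,d\Theta\lesssim\Lambda^{-1}.
\end{equation}

\subsection{Reduction to sublevel sets}
Define $\Gamma=(\Gamma_1,\Gamma_2,\Gamma_3)$ by
$$\Gamma_1=r^{a-1}f'(A)-X,\qquad\Gamma_2=\qq'(\Theta),\qquad\Gamma_3=r^{a-3}g(A)+\qq(\Theta),\qquad g=\tfrac13(af-Af').$$
Then $\partial_AP=r\Gamma_1$, $\partial_\Theta P=r^3\Gamma_2$ and $\partial_rP=3r^2\Gamma_3+A\Gamma_1$, so that $|\nabla P|\approx|\Gamma|$ on $\Omega$. By \eqref{e:vir} and Proposition~\ref{p:gap},
\begin{equation}\label{e:g}
g=\frac{af}2\,\frac{\|u_j'\|^2}{\lambda_j},\qquad\text{hence}\quad\frac jJ\lesssim g\lesssim1 .
\end{equation}

\begin{lemma}\label{l:ibp}
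Let $S(h)=\int_{\{|\Gamma|\le h\}}W\,dr\,dA\,d\Theta$ and $\eps=\max\big((J/t)^{1/2},\Lambda J/t\big)$. Then
$$|K_{j,l}|\lesssim n^{-3}\sum_{i\ge0}8^{-i}S(2^i\eps).$$
\end{lemma}

\begin{proof}
On $\Omega$ we have $|X|+|\qq|+|\qq'|\lesssim1+|\Gamma|$. Hence $|\partial^\beta P|\lesssim J^{|\beta|-1}+|\nabla P|$ for $|\beta|\ge2$. Let $\ell=1/(t\eps)$, so that $tJ\ell^2\le1$ and $\Lambda J\ell\le1$. In the variables $y=(r,A,\Theta)/\ell$, the phase $\Psi=tP$ and the amplitude satisfy
$$|\nabla_y\Psi|\approx|\Gamma|/\eps,\qquad|\partial_y^\beta\Psi|\lesssim1+|\nabla_y\Psi|\quad(|\beta|\ge2),\qquad|\partial_y^\beta b|\lesssim W.$$
The operator $(1+|\nabla_y\Psi|^2)^{-1}(1-i\nabla_y\Psi\cdot\nabla_y)$ leaves $e^{i\Psi}$ invariant. Its coefficients, together with all their derivatives, are $O((1+|\nabla_y\Psi|)^{-1})$. Three integrations by parts give $|K_{j,l}|\lesssim n^{-3}\int(1+|\Gamma|/\eps)^{-3}W$, and the lemma follows.
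\end{proof}

\subsection{Measure of the sublevel sets}
Fix $l_0\geq0$ such that $2^{l_0}\ge C_0$. By Lemma~\ref{l:dw},
\begin{equation}\label{e:dw}
f'\approx1\quad\text{and}\quad g\approx1\qquad\text{if }l>l_0.
\end{equation}

\begin{lemma}\label{l:sub}
There is $C_1\geq1$ such that the following holds for all $h>0$.
\begin{enumerate}
\item If $l\le l_0$, then $S(h)\lesssim\min(1,Jh^2/j)$ for $a\ne3$, and $S(h)\lesssim\min(1,h)$ for $a=3$.
\item If $l>l_0$, then $S(h)\lesssim h\min(h,\Lambda^{-1})$.
\item If $l>l_0$ and $X\notin[C_1^{-1},C_1]$, then $S(h)\lesssim\Lambda^{-1}\min(1,h^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{e:W}, we always have $S(h)\lesssim\Lambda^{-1}\le1$. We may thus assume $h\le h_0$, where $h_0$ is a small constant. In the situation of (3), for $C_1$ large, \eqref{e:dw} shows that $\{|\Gamma_1|\le h_0\}$ is empty. It remains to prove (1) and (2).

\emph{First case: $|X|\ge2h_0$.} The condition $|\Gamma_2|\le h$ confines $\Theta$ to an interval of length $O(h)$, on which $\qq=\qq_0+O(h^2)$ for some constant $\qq_0$. Now fix $A$. If $a\ne1$, the condition $|\Gamma_1|\le h$ forces $|f'(A)|\gtrsim1$, and confines $r$ to an interval of length $O(h)$. If $a=1$, the condition $|\Gamma_3|\le h$ gives $|r^{-2}g(A)+\qq_0|\lesssim h$, and confines $r$ to an interval of length $O(h/g(A))$. We integrate first in $\Theta$ using \eqref{e:W}, then in $r$, then in $A$, and obtain
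$$S(h)\lesssim\frac h{\min g}\,\min(h,\Lambda^{-1}).$$
The factor $1/\min g$ is needed only for $a=1$. By \eqref{e:g} and \eqref{e:dw}, this proves (1) and (2) in this case.

\emph{Second case: $|X|<2h_0$.} On $\{|\Gamma_1|\le h\}$, the variable $A$ belongs to $\mathcal C=\{A\in\mathcal I_l:|f'(A)|\le Ch_0\}$. For $l>l_0$ this set is empty, by \eqref{e:dw}. In general we have $|f'|\approx\mu|\lambda'|/\lambda$ and
$$f''=\frac{af}2\Big(\frac{\mu_*^2\lambda''}\lambda+\Big(\frac a2-1\Big)\Big(\frac{\mu_*\lambda'}\lambda\Big)^2\Big).$$
For $h_0$ small, Proposition~\ref{p:nd} thus gives $f''\ge c>0$ on $\mathcal C$, with $c$ independent of $h_0$. In particular, $f'$ can cross the levels $\pm Ch_0$ only upwards, so that $\mathcal C$ is an interval. For fixed $r$, the condition $|\Gamma_1|\le h$ then confines $A$ to an interval of length $O(h)$. This gives $S(h)\lesssim h$, as required for $a=3$.

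For $a\ne3$, fix $\Theta$ instead. On $\{|\Gamma|\le h\}$, the two quantities $T_1=r^{a-1}f'=O(1)$ and $T_3=r^{a-3}g\approx1$ are constant up to $O(h)$. With $\nu=\frac{a-1}{a-3}$, the same is true of $T_1T_3^{-\nu}=f'g^{-\nu}$, which depends only on $A$. Since $3g'=(a-1)f'-Af''$, we have
$$(f'g^{-\nu})'=g^{-\nu}\big((1+O(h_0))f''+O(h_0^2)\big)\gtrsim1\quad\text{on }\mathcal C.$$
So $A$ is confined to an interval of length $O(h)$. For each such $A$, the condition on $T_3$ confines $r$ to an interval of length $O(h)$. Integrating in $\Theta$ with \eqref{e:W}, we get $S(h)\lesssim h^2$.
\end{proof}

\subsection{End of the proof of Theorem~\ref{t:disp}}
Each bound in Lemma~\ref{l:sub} grows at most by a factor $4$ when $h$ is doubled. By Lemma~\ref{l:ibp}, $n^3|K_{j,l}|$ is therefore controlled by that bound at $h=\eps$.

\emph{The first regime: $l\le l_0$.} Here $\Lambda\lesssim1$, so that $\min(1,\eps^2)\lesssim J/t$. For $a\ne3$ we obtain
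$$\sum_{l\le l_0}|K_{j,l}|\lesssim\sum_{l\le l_0}\frac{J^2}{n^3j\,t}=\sum_{l\le l_0}\frac{\log^2(3j)}{nj\,t}\lesssim\frac{\log^2(3j)}{j^2\,t}.$$
For $a=3$, the sum is $\lesssim\sum_{l\le l_0}n^{-3}(J/t)^{1/2}\lesssim j^{-2}t^{-1/2}$.

\emph{The second regime: $l>l_0$.} Here $n=j$, and $J$ does not depend on $l$. Since $X=2^{3l/4}x_2/t$, we have $X\in[C_1^{-1},C_1]$ for a bounded number of indices $l$. For these we use $\eps\min(\eps,\Lambda^{-1})\le J/t$. For the others we use
$$\sum_{l>l_0}\frac{\min(1,\eps^2)}\Lambda\le\sum_{l>l_0}\Big(\frac J{t\Lambda}+\min\Big(\frac1\Lambda,\frac{\Lambda J^2}{t^2}\Big)\Big)\lesssim\frac Jt .$$
Hence $\sum_{l>l_0}|K_{j,l}|\lesssim j^{-2}\log(3j)/t$. Summing both regimes over $j$ proves the upper bound.

\emph{The lower bound.} Let $F=\lambda_1^{a/2}$, and let $\alpha_c$ be a minimum point of $F$. Then $F''(\alpha_c)>0$ by Proposition~\ref{p:nd}. Choose $\rho_0>0$ with $\varphi(\rho_0^2\lambda_1(\alpha_c))\ne0$. Let $\psi\in\mathcal S(G)$ have partial Fourier transform $\chi(\rho,\alpha,\theta)u_1(\rho(x_1+\theta),\alpha)$ in the coordinates \eqref{e:coord}, where $\chi\ge0$ is a bump function concentrated near $(\rho_0,\alpha_c,0)$. With $y=-\frac a3\rho_0^{a-3}F(\alpha_c)$, we have
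$$U_a(t)\psi(0,0,0,ty)=\iint e^{it(\rho^aF(\alpha)+y\rho^3)}B(\rho,\alpha)\,d\rho\,d\alpha,$$
where $B$ is smooth, has constant sign, and $B(\rho_0,\alpha_c)\ne0$. For $a\ne3$, the phase has a critical point at $(\rho_0,\alpha_c)$, with Hessian
$$\operatorname{diag}\big(a(a-3)\rho_0^{a-2}F(\alpha_c),\ \rho_0^aF''(\alpha_c)\big).$$
By stationary phase, the modulus of the integral is equivalent to $c|t|^{-1}$ with $c>0$. For $a=3$, the phase is $\rho^3(F(\alpha)-F(\alpha_c))$, and stationary phase in $\alpha$ gives $c|t|^{-1/2}$. \qed

\begin{remark}
The last computation confirms the role of critical points anticipated in \cite{HL}. It applies to any critical point $\alpha_c$ of any $\lambda_j$. For $a\ne3$, stationary phase in $\rho$ leaves a phase proportional to $F(\alpha)^{3/(3-a)}$. If $\lambda_j-\lambda_j(\alpha_c)$ vanished to order $m\ge3$, the decay could be no better than $|t|^{-\frac12-\frac1m}$.
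\end{remark}

\section{Strichartz estimates and proof of Theorem~\ref{t:str}}\label{s:str}

\subsection{Sufficiency}
Let $a\ne3$. Theorem~\ref{t:disp}, with $\varphi^2$ in place of $\varphi$, gives $\|U_a(t)U_a(t')^*\|_{L^1\to L^\infty}\lesssim(1+|t-t'|)^{-1}$. For a uniformly bounded family of operators on $L^2$, this decay implies boundedness from $L^2$ to $L^q(\R;L^p)$ for all admissible pairs, by \cite[Theorem 1.2]{KT}. This is the ``if'' part of (1).

By scaling, $e^{itL^{a/2}}\varphi(N^{-2}L)$ has norm $O(N^\gamma)$ between the same spaces. For $p<\infty$, assertion (2) follows from the Littlewood--Paley inequality on $G$ (a consequence of the multiplier theorem of \cite{Chr}) and Minkowski's inequality. For $p=\infty$ and $2<q<\infty$, a dyadic decomposition gives
$$\|L^{-\gamma}e^{itL^{a/2}}\|_{L^1\to L^\infty}\lesssim\sum_{N\in2^{\mathbb Z}}\frac{N^{2a/q}}{1+N^a|t|}\lesssim|t|^{-2/q}.$$
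We conclude by the $TT^*$ argument and the Hardy--Littlewood--Sobolev inequality.

\subsection{Necessity}
We lift the travelling waves of \cite{BGX} from the Heisenberg quotient. Choose $E_0>0$ with $\varphi(E_0)\ne0$, and a bump function $\chi\ge0$ concentrated near $\xi=(0,E_0,0)$. The normalized Gaussian
$$\psi_\xi(x_1)=(\xi_3/\pi)^{1/4}e^{-\xi_3(x_1+\xi_2/\xi_3)^2/2}$$
is an eigenfunction of $H_{(\xi_2,\xi_3,0)}$ with eigenvalue $\xi_3$. Hence the spectral measure $\nu_\xi$ of $H_\xi$ in the state $\psi_\xi$ satisfies
\begin{equation}\label{e:qm}
\int(E-\xi_3)^2d\nu_\xi(E)=\|(H_\xi-\xi_3)\psi_\xi\|^2\lesssim\xi_4^2 .
\end{equation}
For $0<\delta\le1$, let $f_\delta\in\mathcal S(G)$ have partial Fourier transform $\chi(\xi_2,\xi_3,\xi_4/\delta)\psi_\xi(x_1)$. Then $\|f_\delta\|\approx\delta^{1/2}$. For $z=(z_2,z_3,z_4)$, let $\tau_z$ be the translation by $z$ in the variable $x'$. By \eqref{e:qm},
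$$\big(U_2(t)f_\delta,\tau_zf_1\big)=(2\pi)^{-3}\int e^{iz\cdot\xi}\chi(\xi_2,\xi_3,\xi_4/\delta)\chi(\xi)\Big(e^{it\xi_3}\varphi(\xi_3)+O\big((1+|t|)\delta\big)\Big)d\xi .$$
For small $\delta$ and a small constant $c$, this has modulus $\gtrsim\delta$ when $|t|,|z_4|\le c/\delta$ and $|z_2|,|z_3+t|\le c$. Young's inequality gives $\|(v,\tau_zf_1)\|_{L^p_z}\lesssim\|v\|_{L^p(G)}$. The estimate in (1) therefore implies $\delta^{1-1/q-1/p}\lesssim\delta^{1/2}$, that is, $\frac1q+\frac1p\le\frac12$.

To exclude $(q,p)=(2,\infty)$, we adapt the random path argument of Montgomery-Smith \cite{MS}. By duality, the estimate would imply
$$\Big\|\int_0^TU_2(-t)\tau_{z(t)}f_1\,dt\Big\|^2\lesssim T$$
for every measurable path $z(\cdot)$ and every $T>0$. Take $z(t)=(0,-t,Y_t)$, where $Y$ is a Cauchy process, so that $\mathbb E\,e^{i\xi_4(Y_t-Y_{t'})}=e^{-|\xi_4||t-t'|}$. We take the expectation, divide by $T$ and let $T\to\infty$. Fatou's lemma gives
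$$\iint\frac{|\xi_4|}{\xi_4^2+(E-\xi_3)^2}\,\varphi(E)^2\chi(\xi)^2\,d\nu_\xi(E)\,d\xi<\infty .$$
But by \eqref{e:qm}, half of the mass of $\nu_\xi$ lies in $\{|E-\xi_3|\le C|\xi_4|\}$. So the integral diverges like $\int d\xi_4/|\xi_4|$. This contradiction completes the proof of Theorem~\ref{t:str}. \qed

\begin{proof}[Proof of Corollary~\ref{c:nls}]
Let $\mathcal X=C_b(\R;\dot H^3)\cap L^4(\R;L^\infty)$. By Theorem~\ref{t:str}(2), $e^{itL}$ maps $\dot H^3$ to $\mathcal X$. By Minkowski's inequality, the Duhamel operator then maps $L^1(\R;\dot H^3)$ to $\mathcal X$. The product rule $\|vw\|_{\dot H^3}\lesssim\|v\|_\infty\|w\|_{\dot H^3}+\|w\|_\infty\|v\|_{\dot H^3}$ of \cite{CRT} gives $\|v_1\cdots v_5\|_{L^1\dot H^3}\lesssim\prod\|v_i\|_{\mathcal X}$. The contraction principle in a small ball of $\mathcal X$ yields the solution. The limits exist because $|u|^4u\in L^1(\R;\dot H^3)$.
\end{proof}

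\section{General Carnot groups and proof of Theorem~\ref{t:gen}}\label{s:gen}

\subsection{Setting}
Let $\delta_r$ denote the dilations of $G$ and $\g$, and $\mathcal Q$ the homogeneous dimension. Extend the scalar product of $\g_1$ to $\g$. For $Y\in\g$, define the selfadjoint operator $D_Y$ by $\tau_{\exp(sY)}=e^{-isD_Y}$. It commutes with $L$.

Choose a real $\varphi_1\in C_c^\infty(0,\infty)$ equal to $1$ on $r^{-2}\supp\varphi$ for all $r\in[1,2]$. By Hulanicki's theorem \cite{Hul}, the convolution kernel $\psi$ of $\varphi_1(L)$ is a Schwartz function. If $F\varphi_1=F$, the kernel of $F(L)$ is $x\mapsto(F(L)\psi,\tau_x\psi)$. By homogeneity, the kernel $K_t$ of $U_a(t)$ thus satisfies
\begin{equation}\label{e:scal}
K_t(x)=r^{\mathcal Q}\big(e^{itr^aL^{a/2}}\varphi(r^2L)\psi,\ \tau_{\delta_rx}\psi\big)\qquad\text{for every }r\in[1,2].
\end{equation}
The functions $s\mapsto(\tau_{\exp(sY)}\psi,\psi)$ with $|Y|=1$ are bounded in $L^1(\R)$. Hence
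\begin{equation}\label{e:dens}
\text{for $|Y|=1$, the spectral measure of $D_Y$ in the state $\psi$ has a uniformly bounded density.}
\end{equation}
We estimate $K_t(x)$ in two ways, according to the size of $N(x)=\max(\|\Ad_x\|,\|\Ad_{x^{-1}}\|)\ge1$.

\subsection{Far from the center}
The next lemma is a quantitative instance of the decay of matrix coefficients modulo the center, in the spirit of Howe and Moore \cite{HM}.

\begin{lemma}\label{l:far}
We have $|K_t(x)|\lesssim N(x)^{-1/2}$, uniformly in $t$.
\end{lemma}

\begin{proof}
Since $K_t(x^{-1})=\overline{K_{-t}(x)}$, we may assume that $Y'=\Ad_{x^{-1}}Y$ has norm $N(x)$ for some unit vector $Y$. We have $D_Y\tau_x=\tau_xD_{Y'}$. By \eqref{e:scal} with $r=1$ and \eqref{e:dens},
\[|K_t(x)|\lesssim\|(1+D_Y^2)^{1/2}\psi\|\,\|(1+D_{Y'}^2)^{-1/2}\psi\|\lesssim N(x)^{-1/2}.\qedhere\]
\end{proof}

\subsection{Near the center}
Set $d=k+4$ and
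$$\omega_Z(t)=\big\|\big(1+|t|\,|L^{a/2}+D_Z|\big)^{-1/d}\psi\big\|,\qquad\omega(t)=\sup_{Z\in\z\cap\g_a}\omega_Z(t).$$

\begin{lemma}\label{l:near}
We have $|K_t(x)|\lesssim N(x)^2\omega(t)$.
\end{lemma}

\begin{proof}
Let $\mathcal D=\partial_r\delta_r|_{r=1}$, acting on $\g$, and let $\Xi(x)=\partial_r(x^{-1}\delta_rx)|_{r=1}\in\g$. Differentiating $\Ad_{\delta_rx}=\delta_r\Ad_x\delta_r^{-1}$, we get $\ad\Xi(x)=\Ad_{x^{-1}}[\mathcal D,\Ad_x]$. This has norm $O(N(x)^2)$.

For $Z\in\z$ we have $\Xi(x\exp(-Z))=\Xi(x)-\mathcal DZ$, and $\mathcal D$ is invertible on $\z$. We can therefore write $x=y\exp Z$, with $Z=\sum Z_i$, $Z_i\in\z\cap\g_i$, and $\Xi(y)\perp\z$. Then $|\Xi(y)|\lesssim\|\ad\Xi(x)\|\lesssim N(x)^2$. Since $(\delta_ry)^{-1}\partial_r\delta_ry=r^{-1}\delta_r\Xi(y)$, the vector $v(r)=r^{\mathcal Q}\varphi(r^2L)\tau_{\delta_ry}\psi$ satisfies
$$\|v(r)\|+\|v'(r)\|\lesssim N(x)^2,\qquad r\in[1,2].$$
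Averaging \eqref{e:scal} over $r$, we find
$$K_t(x)=\int_1^2\big(e^{iP(r)}\psi,v(r)\big)dr,\qquad P(r)=r^atL^{a/2}+\sum_{i=1}^kr^iD_{Z_i}.$$

The coefficients of $P$ commute, and we regard them as real functions on their joint spectrum. After collecting equal powers, $P$ is a combination of at most $k+1$ distinct positive powers of $r$. Let $M$ be the largest modulus of its coefficients. A Vandermonde determinant shows that $\sum_{i=1}^{k+1}|P^{(i)}|\gtrsim M$ on $[1,2]$, while all derivatives of $P$ are $O(M)$. So $[1,2]$ splits into a bounded number of intervals, on each of which one of these derivatives has modulus $\gtrsim M$. Van der Corput's lemma gives
$$\Big|\int_1^re^{iP(r')}dr'\Big|\lesssim(1+M)^{-1/d},\qquad r\in[1,2].$$
Now $M\ge|tL^{a/2}+D_{Z_a}|$, where $Z_a=0$ if $a\notin\{1,\dots,k\}$. Hence $\|\int_1^re^{iP(r')}\psi\,dr'\|\lesssim\omega(t)$, and an integration by parts in $r$ concludes the proof.
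\end{proof}

\subsection{End of the proof of Theorem~\ref{t:gen}}
The geometric mean of the bounds in Lemmas~\ref{l:far} and \ref{l:near}, with weights $\frac45$ and $\frac15$, gives
$$\|U_a(t)\|_{L^1\to L^\infty}\lesssim\omega(t)^{1/5}.$$

For (2), it suffices to prove that $\omega_Z(t)\lesssim(1+|t|)^{-1/d}$ uniformly in $Z$. This is clear for $Z=0$. Assume that $a=1$ and $0\ne Z\in\z\cap\g_1$. Then $G=\exp(\R Z)\times G'$, where $G'$ is generated by $Z^\perp\cap\g_1$, and $L=D_{Z/|Z|}^2+L'$. By homogeneity, the joint spectral measure of $(D_{Z/|Z|},\sqrt{L'})$ in the state $\psi$ is
$$c\,\varphi_1(\eta^2+\varrho^2)^2\varrho^{\mathcal Q-2}\,d\eta\,d\varrho .$$
Here $\mathcal Q\ge2$, and $c$ is determined by the total mass $\|\psi\|^2$. In polar coordinates $(\eta,\varrho)=R(\cos\vartheta,\sin\vartheta)$, the operator $L^{1/2}+D_Z$ becomes $R(1+|Z|\cos\vartheta)$, with $R\approx1$. The set where this has modulus at most $h$ has measure $O(h^{1/2})$, uniformly in $Z$. Since $2/d<1/2$, we get $\omega_Z(t)^2\lesssim(1+|t|)^{-2/d}$, as required.

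For (1), note that the travelling waves are the nonzero elements of the spaces $\ker(L^{a/2}+D_Z)$, $Z\in\z\cap\g_a$. Assume there are none. Then $\omega_Z(t)$ decreases to $0$ as $|t|\to\infty$, and it is continuous in $Z$. By Dini's theorem, the convergence is uniform for bounded $Z$. For large $|Z|$, \eqref{e:dens} shows that the set $\{|L^{a/2}+D_Z|\le1\}$ has spectral measure $O(1/|Z|)$, so that $\omega_Z(t)^2\lesssim|Z|^{-1}+|t|^{-2/d}$. Hence $\omega(t)\to0$.

Conversely, let $f$ be a travelling wave. Its dilates are travelling waves too, so we may assume that $\varphi(L)f\ne0$. Then $\|U_a(t)f\|_\infty$ is a positive constant. On the other hand, $U_a(t)$ is uniformly bounded from $L^2$ to $L^\infty$, and $L^1\cap L^2$ is dense in $L^2$. If $\|U_a(t)\|_{L^1\to L^\infty}$ tended to $0$, so would $\|U_a(t)f\|_\infty$, a contradiction. \qed

\end{document}
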